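\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\TT}{\mathcal T}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\dl}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ta}{\theta}
\newcommand{\nb}{\nabla}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\ind}{\mathbf 1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{{:}#1{:}}
\renewcommand{\Re}{\operatorname{Re}}
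\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Non-normalizability and blowup for focusing NLS]
{Non-normalizability of Gibbs measures and finite time blowup for the mass-critical NLS on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain (1997) suggested that a focusing Gibbs measure fails to be normalizable because it is carried by initial data which blow up. We establish a link of this kind for the mass-critical nonlinear Schr\"odinger equations on the one- and two-dimensional tori. In one dimension, the quintic equation with Brownian data of $L^2$-norm at most $K$ is almost surely globally well-posed if and only if the Gibbs measure with cutoff $K$ is normalizable. Just above the threshold, normalized truncations of the Gibbs measure concentrate exponentially fast on blowup data.

In two dimensions, where Brydges and Slade (1996) showed that the measure is never normalizable, we prove that the Wick-ordered cubic equation with Gaussian free field data blows up with positive probability. This holds at every temperature and under every cutoff on the Wick-ordered mass. These data have infinite mass and lie below the scaling-critical space. The main new tool is an inequality replacing energy conservation, which we derive from Gaussian isoperimetry and the invariance of the non-normalizable measure itself.
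\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Focusing Gibbs measures and blowup}

This paper concerns the dynamical meaning of the normalizability problem for focusing Gibbs measures, which goes back to Lebowitz, Rose, and Speer \cite{LRS}. We consider the mass-critical nonlinear Schr\"odinger equation (NLS) on $\T^d=\R^d/\Z^d$, $d=1,2$:
\begin{equation}\label{NLS}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=|u|^{p-2}u,\qquad p=2+\tfrac4d .
\end{equation}
Its Hamiltonian, on $\T^d$ or on $\R^d$, is
\[
H(u)=\frac12\int|\nb u|^2dx-\frac1p\int|u|^pdx .
\]
Let $Q$ be the ground state, that is, the positive radial decaying solution of $\Delta Q-Q+Q^{p-1}=0$ on $\R^d$, and put $m_Q=\|Q\|_{L^2(\R^d)}^2$. Given an inverse temperature $\be>0$, let $\mu$ be the Gaussian measure with formal density $Z^{-1}\exp(-\frac\be2\|u\|_{H^1}^2)\,du$. It is the law of
\[
\frac1{\sqrt\be}\sum_{n\in\Z^d}\frac{g_n}{\jb n}e^{2\pi in\cdot x},\qquad \jb n=(1+4\pi^2|n|^2)^{\frac12},
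\]
where $\Re g_n$ and $\Im g_n$ are independent standard real Gaussian random variables.

We begin with $d=1$ and $\be=1$. Put $V(u)=\frac16\int_\T|u|^6dx$. The Gibbs measure of \cite{LRS} has the partition function
\[
Z_K=\int e^{V(u)}\ind_{\{\|u\|_{L^2}\le K\}}\,d\mu(u).
\]
After the works \cite{LRS,B94}, Oh, Sosoe, and Tolomeo \cite{OST} showed that
\[
Z_K<\infty\quad\Longleftrightarrow\quad K\le\|Q\|_{L^2(\R)} .
\]
See \cite{GLLOW} for rates of divergence above the threshold, and \cite{ZZZ} for sharp tail estimates at the threshold.

Almost every $u_0$ lies in $H^{2/5}(\T)$. By \cite{B93}, it generates a maximal solution $u\in C([0,T^*);H^{2/5}(\T))$, whose norm tends to infinity if the lifespan $T^*=T^*(u_0)$ is finite. When $Z_K<\infty$, the invariant measure argument of \cite{B94} leads to $T^*=\infty$ almost surely on the ball of radius $K$; see \cite[Corollary 1.6]{OST}. In \cite{B97}, Bourgain described a heuristic converse: when normalizability fails, an attempt to normalize pushes the measure onto data which blow up. His remark is the starting point of the discussion in \cite[Subsection 1.2]{OST}. The known proofs of non-normalizability, however, are static and give no information on the flow.

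Our first result shows that the threshold for the measure is also the threshold for the dynamics.

\begin{theorem}\label{THM:1}
Let $d=1$, $\be=1$, and $K>0$.
\begin{itemize}
\item[(i)] \textup{(normalizable case)} If $K\le\|Q\|_{L^2(\R)}$, then $\mu\big(\|u_0\|_{L^2}\le K,\ T^*<\infty\big)=0$.
\item[(ii)] \textup{(non-normalizable case)} If $K>\|Q\|_{L^2(\R)}$, then $\mu\big(\|u_0\|_{L^2}\le K,\ T^*\le T\big)>0$ for every $T>0$.
\end{itemize}
\end{theorem}

Part (i) is the result of \cite{OST} just recalled. Part (ii) is new. Near the threshold, we can prove Bourgain's description in its literal form. For $L\gg1$, define the probability measure
\[
d\rho_{K,L}=Z_{K,L}^{-1}\,e^{V(u)}\ind_{\{\|u\|_{L^2}\le K\}}\ind_{\{V(u)\le L\}}\,d\mu .
\]

\begin{theorem}\label{THM:2}
Let $d=1$ and $\be=1$. There exists $K_*>\|Q\|_{L^2(\R)}$ such that, for $\|Q\|_{L^2(\R)}<K\le K_*$,
\[
\limsup_{L\to\infty}\frac1L\log\rho_{K,L}\big(T^*>L^{-\frac34}\big)\le-\bigg(1-\frac{\|Q\|_{L^2(\R)}^4}{K^4}\bigg)<0 .
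\]
\end{theorem}

\subsection{Blowup for the two-dimensional Gaussian free field}

When $d=2$, the measure $\mu$ is the massive Gaussian free field. Its samples are not functions, and \eqref{NLS} has to be renormalized. Let $\pi_N$ be the projection onto the frequencies $\{|n|\le N\}$. Put $E_N=\pi_NL^2(\T^d)$ and $\sigma_N=\int\|\pi_Nu\|_{L^2}^2d\mu$. For $u\in E_N$, set
\[
V_N(u)=\frac14\int_{\T^2}\big(|u|^4-4\sigma_N|u|^2+2\sigma_N^2\big)dx,\qquad F_N(u)=(|u|^2-2\sigma_N)u .
\]
When $d=1$, we set $V_N=V$ and $F_N=F$. In both cases, $u_N$ denotes the global solution of
\begin{equation}\label{NLSN}
i\partial_tu_N+\Delta u_N+\pi_NF_N(u_N)=0,\qquad u_N(0)=\pi_Nu_0 ,
\end{equation}
and $N$ runs over dyadic integers.

Let $\C^\kappa=B^\kappa_{\infty,\infty}$, so that $H^\kappa\subset\C^{\kappa-d/2}$. For $d=2$, we define the lifespan $T^*(u_0)$ as the supremum of the times $T\ge0$ such that $u_N$ converges in $C([0,T];\C^{\kappa-1})$ for some $\kappa>0$. The limit is the solution of the Wick-ordered cubic NLS. Bourgain's local theory \cite{B96}, which is insensitive to the sign of the nonlinearity, gives $T^*>0$ almost surely. In the defocusing case, he also obtained almost sure global existence.

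In the focusing case, Brydges and Slade \cite{BS} proved that the Gibbs measure is not normalizable, even with a cutoff on the Wick-ordered mass
\[
\mathcal M(u)=\lim_{N\to\infty}\big(\|\pi_Nu\|_{L^2}^2-\sigma_N\big);
\]
see also \cite{OSeT}. To our knowledge, it has since been unknown whether Bourgain's local solutions are almost surely global. They are not.

\begin{theorem}\label{THM:3}
Let $d=2$. For every $\be>0$, every $T>0$, and every non-empty open interval $I\subset\R$,
\[
\mu\big(\mathcal M(u_0)\in I,\ T^*(u_0)\le T\big)>0 .
\]
\end{theorem}

Changing $\be$ amounts to changing the coupling constant, so Theorem \ref{THM:3} covers arbitrarily weak nonlinearities. Theorems \ref{THM:1}\,(ii) and \ref{THM:3} follow from the next result. It says that the addition of a whole sample of $\mu$ does not prevent a concentrated bump of negative energy from collapsing. For $\phi\in C_c^\infty(\R^d)$ and $\ld\gg1$, we regard $\phi_\ld(x)=\ld^{d/2}\phi(\ld x)$ as a function on $\T^d$.

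\begin{theorem}\label{THM:4}
Let $d\in\{1,2\}$. There exists $\al>0$ with the following property. If $\be>0$ and $\phi\in C_c^\infty(\R^d)$ satisfies $\|\phi\|_{L^2}^2\le m_Q+\al$ and $H(\phi)<0$, then
\[
\lim_{\ld\to\infty}\mu\big(\{Y:\ T^*(Y+\phi_\ld)\le\ld^{-\frac32}\}\big)=1 .
\]
\end{theorem}

The classical proofs of blowup rest on conservation of energy and mass. Here the energy is infinite, and so is the mass when $d=2$. We work with \eqref{NLSN}, uniformly in $N$, in four steps.

\begin{enumerate}
\item Let $D(u)$ be the $H^1$-distance from $u$ to a set of typical samples of $\mu$. We use $\frac12D(u)^2-V_N(u)$ in place of the energy. By Gaussian isoperimetry, the region where this quantity exceeds $D(u)-\mathcal E$ has Gibbs measure $O(e^{\be\mathcal E})$. A set of data with much larger Gibbs measure must therefore mostly avoid this region (Proposition \ref{PROP:energy}). Non-normalizability provides such sets for arbitrarily large $\mathcal E$.

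\item We recast the local virial estimate of Merle and Rapha\"el as an inequality for a single $H^1$-function (Lemma \ref{LEM:virial}). Apart from the energy, it involves only finitely many pairings with Schwartz functions, and can thus be transferred to a distribution.

\item We replace the mass by the low-frequency mass contained in any two balls of shrinking radius. This quantity almost decreases (Lemma \ref{LEM:mass}), which keeps the background from feeding the bubble or forming a second one.

\item A Lyapunov function then drives the bubble down to the length scale $N^{-1/2}$ in a time independent of $N$ (Proposition \ref{PROP:main}).
\end{enumerate}

\begin{remark}
Blowup solutions of finite energy on $\T$ were constructed in \cite{OgT}. The log-log regime of Merle and Rapha\"el \cite{MR03,MR05} was transplanted to planar domains by Planchon and Rapha\"el \cite{PR}. Colliander and Rapha\"el \cite{CR} proved its stability in $H^\kappa(\R^2)$, $\kappa>0$, by the $I$-method; see \cite{MMSZ} for higher dimensions. We borrow from \cite{CR} the observation that the local virial argument tolerates an energy error which is polynomially small after rescaling. Periodic versions of these results were anticipated in \cite[Remark 1.8]{OST}, and would give another route to Theorem \ref{THM:1}\,(ii). That route is not available below $L^2$.

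The work closest to Theorem \ref{THM:3} is that of Fan and Mendelson \cite{FM}, who treat small random $L^2(\R^2)$-perturbations of well-prepared data. See also \cite{Bri} for the wave equation. In Theorem \ref{THM:4} with $d=2$, the perturbation has infinite $L^2$-norm. Our estimates for \eqref{NLSN} use neither the $I$-method nor any Strichartz estimate.
\end{remark}

\begin{remark}
(i) Like the works on log-log blowup above, we use the spectral property of Merle and Rapha\"el (Proposition \ref{PROP:spec}). Its published proof is analytic for $d=1$ and numerically assisted for $d=2$.

(ii) We do not decide whether blowup is almost sure above the threshold. We also do not treat $K>K_*$ in Theorem \ref{THM:2}, mass-supercritical powers, or the exact blowup rate.
\end{remark}

\subsection{Notations}

We write $\jb{f,g}=\Re\int_{\T^d}f\bar g\,dx$ and $(f,g)=\Re\int_{\R^d}f\bar g\,dy$. The Littlewood--Paley projections on $\T^d$ are $\Delta_j$, $j\ge0$. Fix a smooth non-increasing function $\zeta$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and let $S_M$ be the multiplier with symbol $\zeta(|n|/M)$. By duality and interpolation,
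\begin{equation}\label{dual}
|\jb{Z,\psi}|\les_\kappa\|Z\|_{\C^{-\kappa}}\|\psi\|_{L^1}^{1-\kappa}\|\psi\|_{W^{1,1}}^{\kappa},\qquad0<\kappa<1 .
\end{equation}
For $g=(\ld,x_0,\gamma)$ and a function $f$ on $\R^d$, possibly periodic, put
\[
T_gf(y)=e^{-i\gamma}\ld^{-\frac d2}f(x_0+\ld^{-1}y),\qquad y\in\R^d .
\]
Thus $\ld$ is an inverse length. We set $\eta=\frac1{50}$, and $\ta>0$ is a sufficiently small absolute constant.

The only property of the lifespan used in the blowup results is:
\begin{equation}\label{life}
T<T^*(u_0)\quad\Longrightarrow\quad\sup_N\sup_{0\le t\le T}\|u_N(t)\|_{\C^{\kappa-d/2}}<\infty\ \text{ for some }\kappa\in(0,\tfrac12).
\end{equation}
For $d=2$, this holds by definition. For $d=1$, it follows from the local theory \cite{B93,B94}, by which $u_N\to u$ in $C([0,T];H^{1/4})$ for $T<T^*$.

Section \ref{SEC:energy} contains the energy inequality, and Section \ref{SEC:virial} the local virial estimate. We combine them in Section \ref{SEC:conc} and deduce the theorems in Section \ref{SEC:proofs}.

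\section{An energy inequality from Gaussian isoperimetry}\label{SEC:energy}

Let $\mu_N$ be the image of $\mu$ under $\pi_N$, and let $d\rho_N=e^{\be V_N}d\mu_N$. The flow of \eqref{NLSN} on $E_N$ preserves Lebesgue measure, the $L^2$-norm, and $\frac12\|\nb u\|_{L^2}^2-V_N(u)$. Hence it preserves the infinite measure $\rho_N$.

Given $R\ge1$, we define a compact set $G=G_{N,R}\subset E_N$. When $d=1$, it consists of those $Y$ with $\|Y\|_{L^\infty}+\|Y\|_{H^{1/4}}\le R$. When $d=2$, it is given by
\[
|V_N(Y)|+\|Y\|_{\C^{-\ta}}+\|Y^2\|_{\C^{-\ta}}+\|\wick{|Y|^2}\|_{\C^{-\ta}}+\|F_N(Y)\|_{\C^{-\ta}}\le R ,
\]
where $\wick{|Y|^2}=|Y|^2-\sigma_N$. The $\mu_N$-expectations of all these quantities are bounded uniformly in $N$. For $d=2$, these are the standard bounds on Wick powers, which follow from a second moment computation and hypercontractivity; see \cite{DPD,OTh}. Thus $\mu_N(G)\ge1-C/R$. We always take $R$ so large that $\mu_N(G)\ge\frac12$ for all $N$.

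\begin{lemma}\label{LEM:pert}
Let $u=Y+h$ with $Y\in G$ and $h\in E_N$, and let $\psi\in H^1(\T^d)$. Then, uniformly in $N$,
\begin{align}
\big|V_N(u)-\tfrac1p\|h\|_{L^p}^p\big|&\les_R(1+\|h\|_{L^p})^{p-1}(1+\|h\|_{H^1})^{3\ta},\label{P1}\\
|\jb{F_N(u)-F(h),\psi}|&\les_R(1+\|h\|_{L^p})^{p-2}(1+\|h\|_{H^1})^{2\ta}\|\psi\|_{L^p}^{1-\ta}\|\psi\|_{H^1}^\ta .\label{P2}
\end{align}
\end{lemma}

\begin{proof}
For $d=1$, use $\|Y\|_{L^\infty}\le R$ with the H\"older and Sobolev inequalities. For $d=2$, we have
\begin{align*}
V_N(u)-\tfrac14\|h\|_{L^4}^4&=V_N(Y)+\jb{F_N(Y),h}+\jb{\wick{|Y|^2},|h|^2}+\tfrac12\jb{Y^2,h^2}+\jb{Y,|h|^2h},\\
F_N(u)-F(h)&=F_N(Y)+2\,\wick{|Y|^2}\,h+Y^2\bar h+2Y|h|^2+\bar Yh^2 .
\end{align*}
Apply \eqref{dual} with $\kappa=\ta$. A product of at most three functions is bounded in $L^1$ by their $L^4$-norms, and in $W^{1,1}$ by their $H^1$-norms.
\end{proof}

For $u\in E_N$ and $\mathcal E>0$, define
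\[
D(u)=\min_{Y\in G}\|u-Y\|_{H^1},\qquad
B_{\mathcal E}=\big\{u\in E_N:\ \tfrac12D(u)^2-V_N(u)>D(u)-\mathcal E\big\}.
\]
Let $\Sigma_{\mathcal E}$ be the set of data in $E_N$ whose solution to \eqref{NLSN} satisfies
\begin{equation}\label{Sigma}
\int_0^1\ind_{B_{\mathcal E}}(u_N(t))\,e^{\frac\be2D(u_N(t))}\,dt\le1 .
\end{equation}

\begin{proposition}\label{PROP:energy}
For all $N$ and $\mathcal E$, we have $\rho_N(B_{\mathcal E})+\rho_N(E_N\setminus\Sigma_{\mathcal E})\le C_\be\,e^{\be\mathcal E}$.
\end{proposition}

\begin{proof}
Since $\mu_N(G)\ge\frac12$, the Gaussian isoperimetric inequality \cite{Bor,ST} gives $\mu_N(D\ge x)\le e^{-\be x^2/2}$ for $x\ge0$. On $B_{\mathcal E}$, we have $V_N<\mathcal E+\frac12D^2-D$. Decomposing according to $k\le D^2<k+1$, we obtain
\[
\int_{B_{\mathcal E}}e^{\frac\be2D}d\rho_N\le e^{\be\mathcal E}\int e^{\frac\be2(D^2-D)}d\mu_N\le e^{\be\mathcal E}\sum_{k=0}^\infty e^{\frac\be2(1-\sqrt k)} .
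\]
By invariance and Tonelli's theorem, the left-hand side equals the $\rho_N$-integral of the left-hand side of \eqref{Sigma}. Markov's inequality completes the proof.
\end{proof}

Isoperimetry is used to prove integrability of Gaussian functionals in a similar way in \cite{FO}, and the splitting into a typical sample and an $H^1$-shift is familiar from the variational method \cite{BG}. Here it is essential that the isoperimetric inequality has the sharp constant, since this reproduces the kinetic energy exactly.

\section{Review of the local virial argument}\label{SEC:virial}

In this section we work on $\R^d$, and all constants depend only on $d$. The ideas are those of Merle and Rapha\"el \cite{MR03,MR05}. We need a version which makes no reference to a solution and has no condition on the momentum, so we include the proof.

\subsection{Spectral property and modulation}

Put $\Ld=\frac d2+y\cdot\nb$, which is skew-symmetric, and let
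\[
Q_1=\Ld Q,\quad Q_2=\Ld^2Q,\quad L_+=-\Delta+1-(p-1)Q^{p-2},\quad L_-=-\Delta+1-Q^{p-2}.
\]
With $c_0=\frac14\|yQ\|_{L^2}^2$, we have the standard identities $H(Q)=0$ and
\begin{equation}\label{alg}
\begin{gathered}
L_+Q_1=-2Q,\quad L_+\nb Q=0,\quad L_-Q=0,\quad L_-(|y|^2Q)=-4Q_1,\quad L_-(yQ)=-2\nb Q,\\
(Q,Q_1)=0,\quad(Q,Q_2)=-\|Q_1\|_{L^2}^2,\quad(|y|^2Q,Q_1)=-4c_0,\quad(y_jQ,\partial_jQ)=-\tfrac12m_Q .
\end{gathered}
\end{equation}
Define $\LL_\pm=\frac12(L_\pm\Ld-\Ld L_\pm)$, that is,
\[
\LL_+=-\Delta+\tfrac2d(p-1)Q^{p-3}y\cdot\nb Q,\qquad\LL_-=-\Delta+\tfrac2dQ^{p-3}y\cdot\nb Q .
\]
Finally, put $\|\eps\|_*^2=\int(|\nb\eps|^2+e^{-|y|}|\eps|^2)\,dy$.

\begin{proposition}[\cite{MR05} for $d=1$, \cite{FMR} for $d=2$]\label{PROP:spec}
There exists $c>0$ such that
\[
(\LL_+\eps_1,\eps_1)+(\LL_-\eps_2,\eps_2)\ge c\big(\|\eps_1\|_*^2+\|\eps_2\|_*^2\big)
\]
for all real $\eps_1,\eps_2\in H^1(\R^d)$ with $\eps_1\perp Q,Q_1,yQ$ and $\eps_2\perp Q_1,Q_2,\nb Q$ in $L^2$.
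\end{proposition}

We fix the symmetries by the conditions
\begin{equation}\label{orth}
(w-Q,\varphi)=0\quad\text{for all }\varphi\in\mathcal O:=\{|y|^2Q,\ y_1Q,\dots,y_dQ,\ iQ_2\}.
\end{equation}
By \eqref{alg}, the matrix of pairings between $\mathcal O$ and $Q_1,\partial_1Q,\dots,\partial_dQ,iQ$ is diagonal and invertible. In particular,
\begin{equation}\label{diffeo}
g\mapsto\big((T_gQ-Q,\varphi)\big)_{\varphi\in\mathcal O}\ \text{ is a diffeomorphism near }g=(1,0,0).
\end{equation}
In the following, $\dl_1>0$ is a small constant depending only on $d$, and $0<\dl\ll\dl_1^2$.

\begin{lemma}\label{LEM:stab}
Given $\dl$, there exists $\al\in(0,\dl)$ such that the following holds. Let $f\in H^1(\R^d)\setminus\{0\}$ satisfy $\|f\|_{L^2}^2\le m_Q+5\al$ and $H(f)\le\al\|f\|_{L^p}^p$.
\begin{itemize}
\item[(i)] We have $\|T_gf-Q\|_{H^1}\le\dl$ for some $g$.
\item[(ii)] If $f$ satisfies \eqref{orth} and $\|f-Q\|_{L^2}^2\le3\dl_1$, then $\|f-Q\|_{H^1}\le\dl$.
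\end{itemize}
\end{lemma}

\begin{proof}
The function $(1+3\al)f$ has negative energy and mass at most $m_Q+O(\al)$. The variational characterization of $Q$ (\cite[Lemma 1]{MR05} and \cite{MR03}) therefore gives $g$ with $\|T_gf-Q\|_{H^1}\le\dl'$, where $\dl'\to0$ as $\al\to0$. This proves (i).

In case (ii), $\|T_g^{-1}Q-Q\|_{L^2}\le\dl'+\sqrt{3\dl_1}$, so $g$ is close to $(1,0,0)$. Moreover, $(T_g^{-1}Q-Q,\varphi)=O(\dl')$ for $\varphi\in\mathcal O$. By \eqref{diffeo}, $g=(1,0,0)+O(\dl')$, and hence $\|f-Q\|_{H^1}\les\dl'$.
\end{proof}

\subsection{The virial inequality}

Let $w=Q+\eps_1+i\eps_2$ and $\F$ be tempered distributions, with $\eps_1,\eps_2$ real. Set
\begin{equation}\label{wdot}
\dot w=i(\Delta w-w+\F)-a\Ld w+z\cdot\nb w-i\omega w ,
\end{equation}
where $(a,z,\omega)\in\R\times\R^d\times\R$ solves the linear system $(\dot w,\varphi)=0$, $\varphi\in\mathcal O$. Let $W$ be the function of the form $|y|^2Q+cQ$ with $(W,Q_2)=0$, and define
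\begin{equation}\label{bdef}
\begin{gathered}
\tau=\frac{(\eps_2,Q_1)}{c_0},\qquad\xi=-\frac{4(\eps_2,\nb Q)}{m_Q},\qquad\Gamma=-\frac\tau4W+\frac12\,\xi\cdot yQ,\\
b=\tau-c_0^{-1}(\eps_1,\Ld\Gamma).
\end{gathered}
\end{equation}
A dot over a function of $w$ denotes its derivative in the direction $\dot w$.

There is a finite set $\TT\supset\mathcal O\cup\{Q\}$ of Schwartz functions such that $a,z,\omega,b,\dot b$ depend only on the numbers $(w,\varphi)$ and $(\F,\varphi)$, $\varphi\in\TT$. Put $|w|_\TT=\max_{\varphi\in\TT}|(w,\varphi)|$. For small $\dl_1$, the linear system is uniformly invertible on $\{|w-Q|_\TT\le2\dl_1\}$. On this set, $a,z,\omega,b,\dot b$ are smooth functions of these numbers, affine in $\F$.

\begin{lemma}\label{LEM:virial}
There exist $C,C_1>0$ such that the following holds for all small $\dl$. Let $f$ satisfy \eqref{orth} and $\|f-Q\|_{H^1}\le\dl$. Then, for $(w,\F)=(f,F(f))$, we have $|a|+|b|+|H(f)|\le C\dl$ and
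\begin{align}
\dot b+\eta ab&\ge\tfrac\eta2b^2+c_0^{-1}H(f)_--CH(f)_+,\label{V1}\\
|a-b|&\le C_1\dot b+\tfrac12|b|+CH(f)_+ ,\label{V2}
\end{align}
where $x_\pm=\max(\pm x,0)$.
\end{lemma}

\begin{proof}
Write $f=Q+\eps$. By the Poincar\'e and Sobolev inequalities, $\|\eps\|_{L^p(|y|\le n)}\les n^C\|\eps\|_*$ for $n\ge1$. Hence a monomial of degree $k\le p$ in $\eps$, paired with a Schwartz function, is $O(\|\eps\|_*^k)$. Also, $\|\eps\|_{L^p}^p\les\dl\|\eps\|_*^2$ by the Gagliardo--Nirenberg inequality. We write $\mathrm{Err}$ for any quantity of size $O\big(\dl(|H(f)|+\|\eps\|_*^2)\big)$. Expanding the energy, we find
\begin{equation}\label{Hexp}
2H(f)=-2(\eps_1,Q)+\|\nb\eps\|_{L^2}^2-\int Q^{p-2}\big((p-1)\eps_1^2+\eps_2^2\big)dy+\mathrm{Err}.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 1:} The parameters.
The real and imaginary parts of \eqref{wdot} are
\begin{align*}
\dot\eps_1&=L_-\eps_2-\mathcal R_2-a\Ld(Q+\eps_1)+z\cdot\nb(Q+\eps_1)+\omega\eps_2,\\
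\dot\eps_2&=-L_+\eps_1+\mathcal R_1-a\Ld\eps_2+z\cdot\nb\eps_2-\omega(Q+\eps_1).
\end{align*}
Here $\mathcal R_1+i\mathcal R_2$ collects the terms of $F(Q+\eps)$ of degree at least two in $\eps$. The quadratic part of $\mathcal R_1$ is $\frac2dQ^{p-3}((p-1)\eps_1^2+\eps_2^2)$.

Put $\tilde\eps_2=\eps_2-\Gamma$. By \eqref{alg}, \eqref{orth}, and \eqref{bdef},
\begin{equation}\label{Gamma}
\tilde\eps_2\perp Q_1,Q_2,\nb Q,\qquad L_-\Gamma=\tau Q_1-\xi\cdot\nb Q .
\end{equation}
Pairing $\dot\eps$ with $\mathcal O$ first gives $|a|+|z|+|\omega|\les\|\eps\|_*$, and then
\begin{equation}\label{par}
|a-\tau|+|z-\xi|+\Big|\omega-\frac{(\eps_1,L_+Q_2)}{\|Q_1\|_{L^2}^2}\Big|\les\|\eps\|_*^2 .
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 2:} The identity.
Since $(\eps_2,Q_2)=0$, we have
\[
c_0\dot\tau=2(\eps_1,Q)+(\mathcal R_1,Q_1)-z\cdot(\eps_2,\nb Q_1)-\omega(\eps_1,Q_1).
\]
Inserting \eqref{Hexp} and \eqref{par}, we obtain
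\begin{equation}\label{taudot}
c_0\dot\tau=-2H(f)+\mathcal Q(\eps_1)+(\LL_-\eps_2,\eps_2)-\xi\cdot(\eps_2,\nb Q_1)+\mathrm{Err},
\end{equation}
where
\[
\mathcal Q(\eps_1)=(\LL_+\eps_1,\eps_1)-\|Q_1\|_{L^2}^{-2}(\eps_1,L_+Q_2)(\eps_1,Q_1).
\]
In particular, $|\dot\tau|\les|H(f)|+\|\eps\|_*^2$. Also, $|\dot\xi|\les\|\eps\|_*^2$ because $L_+\nb Q=0$ and $(Q,\nb Q)=0$. Hence $(\eps_1,\Ld\dot\Gamma)=\mathrm{Err}$. By \eqref{Gamma} and \eqref{par}, we have $(\dot\eps_1,\Ld\Gamma)=(\tilde\eps_2,L_-\Ld\Gamma)+\mathrm{Err}$. The definition of $\LL_-$ as a commutator gives
\begin{align*}
(\LL_-\eps_2,\eps_2)-(\tilde\eps_2,L_-\Ld\Gamma)
&=(\LL_-\tilde\eps_2,\tilde\eps_2)-(\eps_2,\Ld L_-\Gamma)\\
&=(\LL_-\tilde\eps_2,\tilde\eps_2)+\xi\cdot(\eps_2,\Ld\nb Q).
\end{align*}
As $\Ld\nb Q-\nb Q_1=-\nb Q$, we conclude from \eqref{bdef} and \eqref{taudot} that
\begin{equation}\label{bdot}
c_0\dot b=-2H(f)+\mathcal Q(\eps_1)+(\LL_-\tilde\eps_2,\tilde\eps_2)+\tfrac14m_Q|\xi|^2+\mathrm{Err}.
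\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 3:} Coercivity.
By \eqref{alg}, $\LL_+Q_1=\frac12L_+Q_2+Q_1$ and $(Q_1,L_+Q_2)=2\|Q_1\|_{L^2}^2$. Hence $Q_1$ lies in the kernel of the symmetric bilinear form of $\mathcal Q$. Write $\eps_1=\tilde\eps_1+\kappa_1Q+\kappa_2Q_1$ with $\tilde\eps_1\perp Q,Q_1$. By \eqref{orth}, $\tilde\eps_1\perp yQ$ and $|\kappa_2|\les\|\tilde\eps_1\|_*+|\kappa_1|$. Proposition \ref{PROP:spec} thus yields
\[
\mathcal Q(\eps_1)=\mathcal Q(\tilde\eps_1+\kappa_1Q)\ge c\|\eps_1\|_*^2-C(\eps_1,Q)^2 ,
\]
and $(\eps_1,Q)^2=\mathrm{Err}$ by \eqref{Hexp}.

Let $q=\|\eps_1\|_*^2+\|\tilde\eps_2\|_*^2+|\xi|^2$. Since $|b-\tau|\les\|\eps\|_*^2$, we have $\|\eps\|_*^2\les q+b^2$. From \eqref{par}, \eqref{bdot}, and Proposition \ref{PROP:spec}, we get
\[
c_0\dot b\ge H(f)_--3H(f)_++cq-C\dl b^2,\qquad|a-b|\le C(q+b^2).
\]
As $|b|\les\dl$, these two bounds imply \eqref{V1} and \eqref{V2} for small $\dl$.
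\end{proof}

\section{Concentration for the truncated dynamics}\label{SEC:conc}

Fix a small $\dl$, and let $\al$ be as in Lemma \ref{LEM:stab}. This section is devoted to the following deterministic statement.

\begin{proposition}\label{PROP:main}
Given $A$, $R$, and $\be$, the following holds for all large $\ld_0$ and all $N\ge\ld_0^3$. Let $u_0=Y_0+h_0\in\Sigma_{\ld_0^2}$, where $Y_0\in G$ and
\begin{equation}\label{data}
\|h_0\|_{L^2}^2\le m_Q+\al,\qquad\|h_0\|_{H^1}\le A\ld_0,\qquad H(h_0)\le-2\ld_0^2 .
\end{equation}
Then, for each $\ell\in[\ld_0^{5/4},N^{1/2}]$, there exist $t\in[0,\ld_0^{-7/4}]$ and $g=(\ell,x_0,\gamma)$ such that $(T_gu_N(t),Q)\ge\frac12m_Q$. In particular, for $0<\kappa<\frac12$,
\begin{equation}\label{conc}
\sup_{0\le t\le\ld_0^{-7/4}}\|u_N(t)\|_{\C^{\kappa-d/2}}\ge c_\kappa N^{\frac\kappa2}.
\end{equation}
\end{proposition}

Note that concentration occurs at scales $\ell$ which stay fixed as $N\to\infty$. It is therefore inherited by distributional limits of $u_N$ (uniform in time), and is not an effect of the truncation.

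In this section, we write $u=u_N$ and $D=D(u(t))$. Implicit constants may depend on $A,R,\be$, but not on $N$ or $\ld_0$. The constants in front of $\dl$, $\sqrt\dl$, and $\dl_1$ depend only on $d$. The symbol $o(1)$ refers to $\ld_0\to\infty$. We write $x\lea y$ for $x\les\ld^{C\ta}y$ with an absolute constant $C$.

For a Schwartz function $\varphi$, let $\Phi$ be the periodization of $T_g^{-1}\varphi$. Then $(T_gv,\varphi)=\jb{v,\Phi}$ for periodic $v$. For $\ld\ge1$ and $Y\in G$, we have
\begin{equation}\label{Phi}
\|\Phi\|_{W^{k,q}}\les\ld^{k+\frac d2-\frac dq},\qquad|\jb{Y,\Phi}|\les\ld^{\ta-\frac d2},
\end{equation}
where the second bound follows from \eqref{dual}. For $Y\in G$, we also have
\begin{equation}\label{SY}
\|S_MY\|_{L^\infty}+\|M\partial_MS_MY\|_{L^\infty}\les M^\ta .
\end{equation}

\subsection{The bootstrap}

We first choose the initial parameters. By \eqref{data} and the Gagliardo--Nirenberg inequality, $\|h_0\|_{L^p}^p\les\ld_0^2$. Fix $\vartheta\in C_c^\infty((0,1)^d;[0,1])$ with $\int\vartheta^p$ close to $1$, depending on $A$. Averaging over $x_1$, we find a function $f_0=\vartheta(\cdot-x_1)h_0\in H^1(\R^d)$ with $\|f_0\|_{L^p}^p\ge\|h_0\|_{L^p}^p\int\vartheta^p$. Since $\|\nb f_0\|_{L^2}\le\|\nb h_0\|_{L^2}+O(1)$, it follows that $H(f_0)\le-\ld_0^2$.

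Lemma \ref{LEM:stab}\,(i) gives $g=(\ld,x_0,\gamma)$ with $\|T_gf_0-Q\|_{H^1}\le\dl$. Thus $\ld\sim\|\nb f_0\|_{L^2}\les\ld_0$ and $\ld_0^2\le|H(f_0)|\le C\dl\ld^2$. On the ball $U=B(x_0,\frac12)\subset\R^d$, we have
\[
\|h_0-f_0\|_{L^2(U)}^2\le\|h_0\|_{L^2(U)}^2-\|f_0\|_{L^2(U)}^2\le C\dl .
\]
Together with \eqref{Phi}, this gives $(T_gu_0-Q,\varphi)=O(\sqrt\dl)$, uniformly for $\varphi$ in a bounded set of Schwartz functions. By \eqref{diffeo} and the inverse function theorem, we can compose $T_g$ with a symmetry $O(\sqrt\dl)$-close to the identity so that $T_gu_0$ satisfies \eqref{orth}. We call the resulting parameter $g(0)$. Then
\[
\ld_0\le\ld(0)\les\ld_0,\qquad|T_{g(0)}u_0-Q|_\TT\le C\sqrt\dl<\dl_1 .
\]

Now set
\[
w=T_{g(t)}u(t),\qquad\F=\ld^{-2}\,T_{g(t)}\pi_NF_N(u(t)),\qquad ds=\ld^2dt,
\]
and let $g(t)$ solve the ordinary differential equations
\[
\partial_s\log\ld=a,\qquad\ld\,\partial_sx_0=z,\qquad\partial_s\gamma=1+\omega ,
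\]
with $(a,z,\omega)$ determined by $(w,\F)$ as in \eqref{wdot}. By \eqref{NLSN}, we have $\partial_sw=\dot w$, so \eqref{orth} persists. Put
\[
\bar\ld(t)=\max_{[0,t]}\ld,\qquad M=\bar\ld^{\frac32},\qquad r=\bar\ld^{-\frac18}.
\]
For a set $X\subset\T^d$ of one or two points, let $\chi_X(x)=\zeta(\operatorname{dist}(x,X)/r)$. Define
\[
m_X(t)=\int_{\T^d}\chi_X|S_Mu|^2dx,\qquad n(t)=\sup_{j\ge0}2^{-2\ta j}\|\Delta_ju\|_{L^p}.
\]
Let $[0,t_*]$ be the largest interval on which $\bar\ld\le N^{1/2}$ and
\begin{gather}
|w-Q|_\TT\le\dl_1,\qquad n\le\ld^{\frac2p+\ta},\label{B1}\\
\sup_Xm_X\le m_Q+3\al,\label{B2}\\
\bar\ld\le\ld^{1+\ta},\qquad\int_0^t\ld^{2-\eta}dt'\le10^3 .\label{B3}
\end{gather}
All these inequalities are strict at $t=0$. Indeed, $n(0)\les\ld_0^{2/p}$, and \eqref{SY} gives
\begin{equation}\label{m0}
m_X(0)\le m_Q+\al+o(1).
\end{equation}
By \eqref{B3}, we have $\ld\ge\ld_0^{1/2}$ on $[0,t_*]$, and $t_*<1$. Our task is to show that \eqref{B1}--\eqref{B3} are still strict at $t_*$.

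We call $t\in[0,t_*]$ \emph{bad} if $u(t)\in B_{\ld_0^2}$, and \emph{good} otherwise. The set of good times is closed. It contains $0$ by \eqref{data} and \eqref{P1}.

\subsection{Good times}

\begin{lemma}\label{LEM:good}
Let $t$ be good, and write $u(t)=Y+h$ with $Y\in G$ and $\|h\|_{H^1}=D$. Then $D\lea\ld$ and $\|h\|_{L^p}\les\ld^{2/p}$. Moreover, there exists $f$ satisfying \eqref{orth} and $\|f-Q\|_{H^1}\le\dl$ such that
\begin{equation}\label{good}
H(f)\le-\Big(\frac{\ld_0}\ld\Big)^2+\ld^{-\frac1{10}},\qquad|w-f|_\TT+|\F-F(f)|_\TT\le\ld^{-\frac1{10}} .
\end{equation}
\end{lemma}

\begin{proof}
$\bullet$ \textbf{Step 1:} Rough bounds.
We estimate $\|\Delta_jh\|_{L^p}$ by \eqref{B1} when $2^j\le(1+D)^2$, and by $C2^{-j/2}D$ otherwise. This gives $\|h\|_{L^p}\les(1+D)^{4\ta}\ld^{2/p+\ta}$. Since $t$ is good,
\[
\tfrac12D^2-V_N(u)\le D-\ld_0^2 .
\]
With \eqref{P1}, we obtain $D^2\les(1+D)^{C\ta}\ld^{2+p\ta}$. Hence $D\lea\ld$ and $\|h\|_{L^p}\lea\ld^{2/p}$. Using \eqref{P1} again, together with $\frac2p\ge\frac13$, we get
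\begin{equation}\label{Hh}
H(h)\le-\ld_0^2+\ld^{2-\frac14}.
\end{equation}

We have $h=S_Mu-S_MY+(1-S_M)h$. On the $r$-neighborhood $B(X,r)$ of $X$, the last two terms have $L^2$-norm $\les r^{d/2}M^\ta+D/M=o(1)$. Thus \eqref{B2} yields
\begin{equation}\label{two}
\int_{B(X,r)}|h|^2dx\le m_Q+4\al .
\end{equation}
Outside $B(x_0,\frac r2)$, the functions $\Phi$ associated with $\varphi\in\TT$ are smaller than any negative power of $\ld$. Since $(w,Q)\ge m_Q-\dl_1$, the bound \eqref{Phi} and the Cauchy--Schwarz inequality give $\int_{B(x_0,r/2)}|h|^2\ge m_Q-3\dl_1$. Taking $X=\{x_0,x\}$ in \eqref{two}, we obtain
\begin{equation}\label{out}
\int_{B(x,r)\setminus B(x_0,r/2)}|h|^2\le4\dl_1\qquad\text{for every }x\in\T^d .
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 2:} Localization of the energy.
The region $\frac r2\le|x-x_0|\le r$ contains $\sim r^{-1}$ disjoint annuli of width $r^2$. On one of them, $\int|h|^p\lea r\ld^2$. Choose $\chi_1,\chi_2\ge0$ with $\chi_1^2+\chi_2^2=1$ and $|\nb\chi_j|\les r^{-2}$, such that $\chi_1=1$ on the inner side of this annulus and $\chi_1=0$ on the outer side. We have
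\[
\sum_{j=1}^2|\nb(\chi_jh)|^2=|\nb h|^2+\sum_{j=1}^2|\nb\chi_j|^2|h|^2 .
\]
Hence, by \eqref{two},
\[
H(\chi_1h)+H(\chi_2h)-H(h)\lea r\ld^2+r^{-4}.
\]
Divide $\T^d$ into equal cubes $P$ of side between $\frac r2$ and $r$. On each of them,
\[
\|v\|_{L^p(P)}^p\le C\|v\|_{L^2(P)}^{p-2}\big(\|\nb v\|_{L^2(P)}^2+r^{-2}\|v\|_{L^2(P)}^2\big)
\]
with $C=C(d)$. We take $v=\chi_2h$, use \eqref{out}, and sum over $P$. For small $\dl_1$, this gives $H(\chi_2h)\ge\|\chi_2h\|_{L^p}^p-Cr^{-4}$. In view of \eqref{Hh}, we arrive at
\begin{equation}\label{Hloc}
H(\chi_1h)+\|\chi_2h\|_{L^p}^p\le-\ld_0^2+\ld^{2-\frac19}.
\end{equation}

\smallskip\noindent
$\bullet$ \textbf{Step 3:} The profile.
Regard $\chi_1h$ as a function on $\R^d$ supported in $B(x_0,r)$, and put $f_1=T_g(\chi_1h)$. Then $\|f_1\|_{H^1}\lea1$, $H(f_1)=\ld^{-2}H(\chi_1h)$, and $F(f_1)=\ld^{-2}T_gF(\chi_1h)$.

Let $\varphi\in\TT$. Since $\ld^2\le N$, we have $\|\pi_N\Phi-\Phi\|_{H^1}\les1$. Also, $\|\Phi\|_{L^p}\les\ld^{2/p}$. By \eqref{P2} and H\"older's inequality,
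\[
\big|\jb{F_N(u),\pi_N\Phi}-\jb{F(h),\Phi}\big|\lea\ld^{2-\frac2p}.
\]
Together with \eqref{Phi} and the decay of $\Phi$, this shows that
\[
|w-f_1|_\TT+|\F-F(f_1)|_\TT\le\ld^{-\frac14}.
\]
As $w$ satisfies \eqref{orth}, we can add to $f_1$ a combination of the elements of $\mathcal O$, with coefficients $O(\ld^{-1/4})$, to obtain $f$ satisfying \eqref{orth}. The last bound and \eqref{Hloc} now give \eqref{good}.

By \eqref{two}, $\|f\|_{L^2}^2\le m_Q+5\al$. Moreover, $(f,Q)\ge m_Q-\dl_1-o(1)$. Hence $\|f\|_{L^p}\gtrsim1$ and $\|f-Q\|_{L^2}^2\le3\dl_1$. Since $H(f)\le o(1)$, Lemma \ref{LEM:stab}\,(ii) gives $\|f-Q\|_{H^1}\le\dl$. Consequently, $\|\chi_1h\|_{L^p}^p+|H(\chi_1h)|\les\ld^2$, and \eqref{Hloc} yields $\|h\|_{L^p}^p\les\ld^2$.
\end{proof}

\subsection{Bad times}

\begin{lemma}\label{LEM:bad}
We have $D\gtrsim\ld^{1/3}$ on $[0,t_*]$, and
\begin{equation}\label{bad}
\int_{\{t\text{ bad}\}}D^k\,dt=o(1)\qquad\text{for every fixed }k .
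\end{equation}
For some fixed $k$, the time derivatives of
\begin{equation}\label{list}
\log\ld,\qquad b,\qquad(w,\varphi)\ \ (\varphi\in\TT),\qquad m_X,\qquad n^{1+4/\ta}
\end{equation}
are $O(D^k)$ almost everywhere on $[0,t_*]$.
\end{lemma}

\begin{proof}
Write $u=Y+h$ with $Y\in G$ and $\|h\|_{H^1}=D$, and take $\varphi=Q$. By \eqref{B1} and \eqref{Phi},
\[
1\les\jb{h,\Phi}\les\ld^{-\frac2p}\|h\|_{L^p}\les\ld^{-\frac13}D .
\]
In particular, $D\gtrsim\ld_0^{1/6}$, and \eqref{bad} follows from \eqref{Sigma}.

The quantities $\ld$, $M$, and $r^{-1}$ are now bounded by powers of $D$. By \eqref{P2} and \eqref{NLSN}, so are $\|u\|_{H^{-1}}$, $\|F_N(u)\|_{H^{-1}}$, and $\|\partial_tu\|_{H^{-3}}$. The same then holds for the pairings of $w$ and $\F$ with any fixed Schwartz function, for $a,z,\omega$, and for $\partial_t\log\bar\ld$. This deals with the first four items in \eqref{list}.

For the last item, note that $n_j=2^{-2\ta j}\|\Delta_ju\|_{L^p}$ satisfies $n_j\les2^{-\ta j}D$ and $|\partial_tn_j|\les2^{4j}D^C$. Hence $\partial_t(n_j^{1+4/\ta})$ is bounded by a power of $D$, uniformly in $j$.
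\end{proof}

By Lemma \ref{LEM:bad}, each quantity in \eqref{list} differs by $o(1)$ from its value at the most recent good time. At good times, Lemmas \ref{LEM:good} and \ref{LEM:virial} give $(\ld_0/\ld)^2\le C\dl$. We conclude that, on all of $[0,t_*]$,
\begin{equation}\label{improve}
|w-Q|_\TT+|b|\le C\dl,\qquad n\les\ld^{\frac2p},\qquad\ld\ge\ld_0 .
\end{equation}
In particular, \eqref{B1} is strict.

\subsection{The local mass}

\begin{lemma}\label{LEM:mass}
We have $\sup_Xm_X\le m_Q+2\al$ on $[0,t_*]$.
\end{lemma}

\begin{proof}
Fix $X$, and write $\chi=\chi_X$ and $v=S_Mu$. Since $r$ is non-increasing, $\partial_t\chi\le0$. Since $2M\le N$, we have $S_M\pi_N=S_M$. Thus, almost everywhere,
\[
\tfrac12\partial_tm_X\le\jb{\chi v,i\Delta v}+(\partial_t\log M)\jb{\chi v,M\partial_MS_Mu}+\jb{S_M(\chi v),iF_N(u)}=:\mathrm I+\mathrm{II}+\mathrm{III}.
\]
We estimate these terms at a good time, with $u=Y+h$ as in Lemma \ref{LEM:good}. Covering $\T^d$ by balls of radius $r$ and using \eqref{B2}, we get $\|v\|_{L^2}^2\les r^{-2}$. An integration by parts gives
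\[
|\mathrm I|\les r^{-1}\|v\|_{L^2}\|\nb v\|_{L^2}\les r^{-3}M\lea\ld^{2-\frac18}.
\]
By \eqref{good} and Lemma \ref{LEM:virial}, $|\partial_t\log M|\les\ld^2|a|\les\ld^2$. With \eqref{B2} and \eqref{SY}, we get
\[
|\mathrm{II}|\les\ld^2\big(r^{\frac d2}M^\ta+D/M\big)\lea\ld^{2-\frac1{16}}.
\]

For the last term, put $\psi=S_M(\chi v)$. Then $\|\psi\|_{L^p}\les\ld^{2/p}$ and $\|\psi\|_{H^1}\les\ld^2$. Since $H^{2/p}\subset L^p$ and $\|\chi h\|_{H^1}\lea\ld$, we have
\begin{align*}
\|\psi-\chi h\|_{L^p}&\les\|S_MY\|_{L^p}+\|(1-S_M)h\|_{L^p}+\|(1-S_M)(\chi h)\|_{L^p}\\
&\lea1+\ld M^{\frac2p-1}\les\ld^{\frac2p-\frac14}.
\end{align*}
The cancellation $\jb{\chi h,iF(h)}=0$, H\"older's inequality, and \eqref{P2} now give $|\mathrm{III}|\lea\ld^{2-1/4}$.

Therefore $\partial_tm_X\le\ld^{2-1/20}$ at almost every good time. By \eqref{B3} and \eqref{improve}, the integral of this bound is at most $10^3\ld_0^{\eta-1/20}=o(1)$. The bad times contribute $o(1)$ by Lemma \ref{LEM:bad}. These estimates are uniform in $X$, and the lemma follows from \eqref{m0}.
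\end{proof}

\subsection{Proof of Proposition \ref{PROP:main}}

It remains to improve \eqref{B3}. At a good time, the values of $a,b,\dot b$ at $(w,\F)$ and at $(f,F(f))$ differ by $O(\ld^{-1/10})$, by \eqref{good}. Hence Lemmas \ref{LEM:virial}, \ref{LEM:good}, and \ref{LEM:bad} give
\begin{align}
\partial_sb+\eta ab&\ge\tfrac\eta2b^2+c_0^{-1}(\ld_0/\ld)^2-\mathfrak e,\label{O1}\\
|a-b|&\le C_1\partial_sb+\tfrac12|b|+\mathfrak e ,\label{O2}
\end{align}
where $\mathfrak e=C\ld^{-1/10}$ at good times and $\mathfrak e=CD^k$ at bad times. The second bound in \eqref{B3} reads $\int\ld^{-\eta}ds\le10^3$. Since $2\eta<\frac1{10}$, this bound and Lemma \ref{LEM:bad} yield
\begin{equation}\label{err}
\int\ld^\eta\mathfrak e\,ds=o(1).
\end{equation}
Integrating \eqref{O2} and using $|b|\le C\dl$, we get, for $s\le s'$,
\begin{equation}\label{loglam}
\Big|\log\frac{\ld(s')}{\ld(s)}-\int_s^{s'}b\,\Big|\le\frac12\int_s^{s'}|b|+1 .
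\end{equation}

Our Lyapunov function is $J=\ld^\eta b$. By \eqref{O1},
\begin{equation}\label{J}
\partial_sJ\ge\tfrac\eta2\ld^{-\eta}J^2+c_0^{-1}\ld^\eta(\ld_0/\ld)^2-\ld^\eta\mathfrak e .
\end{equation}
Let $s_1$ be the first time at which $J\ge3$, or the final time if there is none.

Before $s_1$, we have $b\le3\ld^{-\eta}$. By \eqref{loglam} and \eqref{B3}, this gives $\ld\les\ld_0$. The second term on the right-hand side of \eqref{J} is then at least $\ld^{-\eta}$ for large $\ld_0$.

After $s_1$, we have $J\ge2$ by \eqref{J} and \eqref{err}. Thus $b>0$, and \eqref{loglam} gives $\ld(s')\ge\frac13\ld(s)$ for $s_1\le s\le s'$.

Since $\ld\ge\ld_0$, the two cases together give $\bar\ld\les\ld$. Moreover, in both cases,
\[
\partial_sJ\ge\tfrac\eta4\ld^{-\eta}(1+J^2)-\ld^\eta\mathfrak e .
\]
We divide by $1+J^2$ and integrate to obtain
\[
\int_0^{t_*}\ld^{2-\eta}dt=\int\ld^{-\eta}ds\le\frac4\eta\big(\pi+o(1)\big)<10^3 .
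\]

Hence \eqref{B1}, \eqref{B2}, and \eqref{B3} are all strict at $t_*$, and maximality forces $\bar\ld(t_*)=N^{1/2}$. Also, $t_*\le10^3\ld_0^{\eta-2}\le\ld_0^{-7/4}$. Since $\ld(0)\le\ld_0^{5/4}$, the function $\ld$ takes every value in $[\ld_0^{5/4},N^{1/2}]$, while $(w,Q)\ge\frac12m_Q$ by \eqref{B1}. This proves the first assertion. Finally, \eqref{dual} and \eqref{Phi} give $|(T_gu,Q)|\les_\kappa\ell^{-\kappa}\|u\|_{\C^{\kappa-d/2}}$. Taking $\ell=N^{1/2}$, we obtain \eqref{conc}. \qed

\section{Blowup in the non-normalizable regime}\label{SEC:proofs}

\subsection{Proof of Theorem \ref{THM:4}}

Fix $\nu\in(0,\frac12)$, and choose $R$ such that $\mu_N(G)\ge1-\nu$ for all $N$. Put
\[
\ld_0^2=\tfrac13|H(\phi)|\ld^2,\qquad h_0=\pi_N\phi_\ld .
\]
Let $\ld$ be large, and let $N$ be large depending on $\ld$. Then $H(h_0)\le-\frac52\ld_0^2$, and \eqref{data} holds with $A=A(\phi)$. The Gaussian random variable $\jb{Y,h_0}_{H^1}$ has variance $O(\ld^2)$. Hence the set
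\[
\Omega=\big\{Y\in G:\ \jb{Y,h_0}_{H^1}\le\ld^{\frac32}\big\}
\]
satisfies $\mu_N(\Omega)\ge1-2\nu$. For a Borel set $S\subset\Omega$, a translation and \eqref{P1} give
\[
\rho_N(S+h_0)=\int_S\exp\Big(\be\big(V_N(Y+h_0)-\tfrac12\|h_0\|_{H^1}^2-\jb{Y,h_0}_{H^1}\big)\Big)d\mu_N(Y)\ge e^{2\be\ld_0^2}\mu_N(S).
\]
Take $S=\{Y\in\Omega:Y+h_0\notin\Sigma_{\ld_0^2}\}$. By Proposition \ref{PROP:energy}, $\mu_N(S)\le C_\be e^{-\be\ld_0^2}\le\nu$.

Proposition \ref{PROP:main} applies to $Y+h_0$ for $Y\in\Omega\setminus S$. Thus, for each large $N$, the solution of \eqref{NLSN} with $u_0=Y+\phi_\ld$ satisfies \eqref{conc} for all $\kappa\in(0,\frac12)$ with $\mu$-probability at least $1-3\nu$. By Fatou's lemma, the probability that this happens for infinitely many $N$ is also at least $1-3\nu$. On that event, \eqref{life} gives $T^*\le\ld_0^{-7/4}\le\ld^{-3/2}$. \qed

\subsection{On the one-dimensional torus}

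\begin{proof}[Proof of Theorem \ref{THM:1}\,\textup{(ii)}]
Since $H(cQ)<0$ for $c>1$, there exists $\phi$ as in Theorem \ref{THM:4} with $\|\phi\|_{L^2}<K$. The event $\{\|Y\|_{L^2}\le K-\|\phi\|_{L^2}\}$ has positive probability. By Theorem \ref{THM:4}, so does its intersection with $\{T^*(Y+\phi_\ld)\le T\}$ for large $\ld$. The law of $Y+\phi_\ld$ is equivalent to $\mu$ by the Cameron--Martin theorem, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
Let $K_*^2=m_Q+\frac\al2$, and fix a small $\nu>0$.

We first bound $Z_{K,L}$ from below. For $\phi=cQ$, we have $\frac12\|\phi'\|_{L^2}^2=c^{-4}\cdot\frac16\|\phi\|_{L^6}^6$. By approximation, we can choose $\phi\in C_c^\infty(\R)$ with $\|\phi\|_{L^2}<K$, and $\ld\sim L^{1/2}$, such that
\[
V(\phi_\ld)=(1-\nu)L,\qquad-H(\phi_\ld)\ge\big(1-m_Q^2K^{-4}-2\nu\big)L .
\]
By symmetry, the event $\{\|Y\|_{L^\infty}\le K-\|\phi\|_{L^2},\ \jb{Y,\phi_\ld}_{H^1}\le0\}$ has probability bounded below independently of $L$. On it, $V(Y+\phi_\ld)=V(\phi_\ld)+O(L^{5/6})$. The Cameron--Martin theorem thus gives
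\begin{equation}\label{ZL}
\liminf_{L\to\infty}L^{-1}\log Z_{K,L}\ge1-m_Q^2K^{-4}-2\nu .
\end{equation}

Next, put $\ld_0^2=\nu L$ and fix an admissible $R$. Let $u\in E_N\setminus B_{3\ld_0^2}$ satisfy $\|u\|_{L^2}\le K$ and $V(u)\le2L$. Write $u=Y+h$ with $Y\in G_{N,R}$ and $\|h\|_{H^1}=D$. Then
\[
\tfrac12D^2-V(u)\le D-3\ld_0^2,\qquad\text{and hence}\qquad D\les L^{\frac12}.
\]
For a large $N_0=N_0(R,\al)$, set $h_0=(1-\pi_{N_0})h$ and $Y_0=Y+\pi_{N_0}h$. Since $\|h\|_{L^2}\le K+R$, we have $Y_0\in G_{N,R'}$ for some $R'\ge R$ independent of $N$ and $L$. Moreover,
\[
\|h_0\|_{L^2}\le K+RN_0^{-\frac14}\le(m_Q+\al)^{\frac12},\qquad H(h_0)\le\tfrac12D^2-V(u)+o(L)\le-2\ld_0^2 ,
\]
where we used \eqref{P1}. Thus \eqref{data} holds with $A\sim\nu^{-1/2}$. By Proposition \ref{PROP:main} with $R'$ in place of $R$, either \eqref{conc} holds or $u\notin\Sigma_{\ld_0^2}$, the latter set being defined with $R'$.

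Let $\mathcal A_N$ be the set of $u\in E_N$ with $\|u\|_{L^2}\le K$ and $V(u)\le2L$ for which \eqref{conc} fails for some $\kappa\in(0,\frac12)$. By the above and Proposition \ref{PROP:energy}, $\rho_N(\mathcal A_N)\le Ce^{3\nu L}$ for large $L$ and $N\ge\ld_0^3$. Now let
\[
\mathcal A=\big\{u\in H^{2/5}(\T):\ \|u\|_{L^2}\le K,\ V(u)\le L,\ T^*(u)>L^{-\frac34}\big\}.
\]
If $u\in\mathcal A$, then $V(\pi_Nu)\to V(u)$. Since $\ld_0^{-7/4}\le L^{-3/4}$, it follows from \eqref{life} that $\pi_Nu\in\mathcal A_N$ for all large $N$. Fatou's lemma gives
\[
\int_{\mathcal A}e^{V}d\mu\le\liminf_{N\to\infty}\rho_N(\mathcal A_N)\le Ce^{3\nu L}.
\]
We divide by $Z_{K,L}$, use \eqref{ZL}, and let $\nu\to0$.
\end{proof}

\subsection{On the two-dimensional torus}

\begin{proof}[Proof of Theorem \ref{THM:3}]
Under $\mu$, we have
\[
\mathcal M(Y)=\frac1\be\sum_{n\in\Z^2}\frac{|g_n|^2-2}{\jb n^2}.
\]
The law of the sum over $|n|\le N$ has support $[-\sigma_N,\infty)$, and $\sigma_N\to\infty$. The remainder is independent of this sum and tends to $0$ in probability. Hence the law of $\mathcal M(Y)$ has support $\R$.

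Fix $\phi$ as in Theorem \ref{THM:4}, and a non-empty bounded open interval $I'$ whose closure lies in $I$. The event $\{\mathcal M(Y)+\|\phi\|_{L^2}^2\in I'\}$ has positive probability. Also,
\[
\mathcal M(Y+\phi_\ld)=\mathcal M(Y)+2\jb{Y,\phi_\ld}+\|\phi\|_{L^2}^2 ,
\]
and $\jb{Y,\phi_\ld}\to0$ almost surely as $\ld\to\infty$, by \eqref{dual}. By Theorem \ref{THM:4}, the event
\[
\big\{\mathcal M(Y+\phi_\ld)\in I,\ T^*(Y+\phi_\ld)\le T\big\}
\]
therefore has positive probability for large $\ld$. We conclude by the Cameron--Martin theorem.
\end{proof}

We close by recording the order of the parameters. The exponents $\eta$ and $\ta$ are absolute constants. We choose $\dl_1$ first, as required by the linear system in \eqref{wdot}, Lemma \ref{LEM:stab}, and Step 2 of Lemma \ref{LEM:good}. We then choose $\dl\ll\dl_1^2$ as in Lemma \ref{LEM:virial}, and $\al$ as in Lemma \ref{LEM:stab}. These three constants depend only on $d$. The parameters $\be$, $A$, and $R$ affect only how large $\ld_0$ must be, and $N$ is sent to infinity last.

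\end{document}
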